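\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\br}{\bar\rho}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\allowdisplaybreaks

\title[Euler--Poisson and Euler--Riesz flows over a non-uniform background]{Global stability of non-constant steady states of the undamped Euler--Poisson and Euler--Riesz systems in three dimensions}
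\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Euler--Poisson system with a non-constant doping profile, and its analogue with the Riesz force $\nabla(-\Delta)^{-\sigma/2}$, $0<\sigma\le2$. There is no relaxation and no viscosity. We prove that small irrotational perturbations of a non-constant steady state remain smooth for all time, decay at essentially the rate known for a uniform background, and scatter. The steady state must satisfy an explicit repulsivity condition, which does not restrict its amplitude. For the Euler--Poisson system this covers all small localized variations of the doping profile and, for adiabatic exponents $\gamma\ge2$, radially non-increasing profiles of arbitrary size together with their small perturbations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study a compressible fluid of mutually repelling particles which moves through a fixed background of density $b(x)$:
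\begin{equation}\label{ER}
\begin{aligned}
&\pa_t\rho+\nabla\cdot(\rho u)=0,\qquad (x,t)\in\R^3\times\R_+,\\
&\pa_tu+u\cdot\nabla u+\nabla h(\rho)=-\nabla|\nabla|^{-\sigma}(\rho-b).
\end{aligned}
\end{equation}
The unknowns are the density $\rho$ and the velocity $u$, and $0<\sigma\le2$. The enthalpy $h$ is smooth on $(0,\infty)$, with $h'>0$ and the normalization $h'(1)=1$. The pressure law $\rho^\gamma/\gamma$, $\gamma\ge1$, corresponds to $h'(\rho)=\rho^{\gamma-2}$.

For $\sigma=2$, \eqref{ER} is the Euler--Poisson system for the electrons in a plasma or a semiconductor, and $b$ is the ion density or \emph{doping profile} \cite{MRS}. In applications $b$ is rarely constant. The state of rest $(\rho,u)=(\br,0)$ is then non-constant as well. If $b$ and $\br$ tend to $1$ at infinity, it is determined by
\begin{equation}\label{steady}
|\nabla|^{\sigma}\big(h(\br)-h(1)\big)+\br=b .
\end{equation}

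\subsection{Main result}
Without a force, arbitrarily small smooth disturbances of a gas can form singularities \cite{Si}. Guo \cite{G} discovered that the Coulomb force prevents this for irrotational flows when $b\equiv1$. His theorem has been extended to non-neutral data \cite{GMP}, to two dimensions \cite{IP,LW} and to one dimension \cite{GHZ}. There are counterparts for warm and cold ions \cite{GP,EJW} and for the two-fluid Euler--Maxwell system \cite{GIP}. Choi, Jung and Lee \cite{CJL} treated the Riesz range $0<\sigma<2$, and the corresponding viscous problem is studied in \cite{SXZ}. All these works perturb a \emph{constant} state and rely on the explicit dispersion relation of the linearized system.

Non-constant steady states are known to be stable when a dissipative mechanism is present. We refer to Guo and Strauss \cite{GS} and Peng \cite{Pe} for relaxation, and to Tan, Wang and Wang \cite{TWW} for viscosity. Without dissipation, the closest results that we know concern semilinear quadratic Schr\"odinger and Klein--Gordon equations with a potential \cite{GHW,Le,PS,LP}. They do not apply to \eqref{ER}, which is quasilinear and whose linearization has a variable principal part and a nonlocal lower order part. To our knowledge, global existence near a non-constant steady state of \eqref{ER} has remained open, even for $\sigma=2$ and $b-1$ small and compactly supported.

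We answer this question for irrotational flows. A smooth function $\br$ will be called \emph{admissible} if
\begin{equation}\label{A0}
|\pa^\alpha(\br-1)|\le C_\alpha\la x\ra^{-3-|\alpha|}\quad\text{for all }\alpha,
\end{equation}
and if there is $K\ge1$ such that, on $\R^3$,
\begin{gather}
K^{-1}\le\br\le K,\qquad K^{-1}\le h'(\br)\le K,\qquad |x|\,|\br-1|\le K,\label{A1}\\
2h'(\br)-x\cdot\nabla\big(h'(\br)\big)\ge K^{-1},\qquad x\cdot\nabla\br\le 2^{-7}K^{-6}\la x\ra^{-2}.\label{A2}
\end{gather}

With $n=\rho-\br$ and $\nabla\times u=0$, the system becomes
\begin{equation}\label{ER1}
\begin{aligned}
&\pa_tn+\nabla\cdot((\br+n)u)=0,\\
&\pa_tu+\nabla\Big(\frac{|u|^2}2+h(\br+n)-h(\br)+|\nabla|^{-\sigma}n\Big)=0 .
\end{aligned}
\end{equation}
Let $\omega(\xi)=(|\xi|^2+|\xi|^{2-\sigma})^{1/2}$, and denote the associated Fourier multiplier by $\omega$ as well. We put
\[
U=\Big(\frac{\omega}{|\nabla|}n,\ -\frac{\nabla}{|\nabla|}\cdot u\Big),\qquad
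\cL_0=\omega J,\qquad J(U_1,U_2)=(U_2,-U_1).
\]
For $\br\equiv1$ the linearization of \eqref{ER1} is $\pa_tU=\cL_0U$. Fix exponents
\begin{equation}\label{beta}
32<p<\infty,\qquad 1<\beta<\beta_0:=\Big(1-\frac2p\Big)\times
\begin{cases}
3/2&\text{if }0<\sigma\le1\text{ or }\sigma=2,\\
4/3&\text{if }1<\sigma<2 .
\end{cases}
\end{equation}
Then $5/4<\beta_0<3/2$. For an integer $N$ we use the norms
\[
\|U(t)\|_X=\|\omega^{-1}U\|_{L^2}+\|U\|_{H^N}+\la t\ra^{\beta}\|U\|_{W^{2,p}},\qquad
\|U\|_Y=\|\omega^{-1}U\|_{L^2}+\|U\|_{H^N}+\|U\|_{W^{N,p'}} .
\]

\begin{theorem}\label{main}
Let $0<\sigma\le2$, let $\br$ be admissible, and let $p,\beta$ satisfy \eqref{beta}. There are $N$, $\e_0>0$ and $C$ with the following property. If
\[
\nabla\times u_0=0,\qquad U_0\in H^\infty,\qquad \e:=\|U_0\|_Y\le\e_0,
\]
then \eqref{ER1} has a unique global solution with $U\in C^\infty([0,\infty);H^\infty)$, and $\sup_{t\ge0}\|U(t)\|_X\le C\e$. In particular,
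\[
\|(\rho-\br,u)(t)\|_{W^{1,\infty}}\le C\e(1+t)^{-\beta}.
\]
Moreover, there is $U_+\in H^N$ such that $\|U(t)-e^{t\cL_0}U_+\|_{H^{N-1}}\to0$ as $t\to\infty$.
\end{theorem}

For the Euler--Poisson system the hypothesis can be expressed through the doping profile alone.

\begin{corollary}\label{doping}
Let $\sigma=2$. Assume one of the following:
\begin{itemize}
\item[(i)] $b_*\equiv1$;
\item[(ii)] $h''\ge0$ (for instance $\gamma\ge2$), and $b_*-1$ is a radially non-increasing Schwartz function of any size.
\end{itemize}
Let $b-1$ be a Schwartz function with $\|\la x\ra^3(b-b_*)\|_{L^\infty}$ sufficiently small, depending on $b_*$ and $h$. Then \eqref{steady} has an admissible solution $\br$, and Theorem \ref{main} applies to it.
\end{corollary}

\begin{remark}
We comment on the hypotheses.
\begin{itemize}
\item[(i)] Every positive $\br$ with \eqref{A0} and $x\cdot\nabla\br\le0$ is admissible if $h''\ge0$. For $1\le\gamma<2$ it is admissible if in addition $(2-\gamma)|x\cdot\nabla\br|<2\br$. Neither condition bounds $\sup\br$, and neither the steady state nor the perturbation has to be radial.
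\item[(ii)] The size $\e_0$ of the perturbation is unrelated to the size of $\br-1$, in the sense that we may take $\e\to0$ with $\br$ fixed. The norm $\|U_0\|_Y$ is finite for all Schwartz data $n_0$, $u_0=\nabla\psi_0$ with $\int n_0\,dx=0$.
\item[(iii)] The exponent $\beta_0$ is the one obtained in \cite{G,CJL} for $\br\equiv1$. We lose an arbitrarily small power of $t$, and we make no attempt to optimize $N$.
\end{itemize}
\end{remark}

\begin{remark}
Condition \eqref{A2} is used only to prove the local smoothing estimate, Proposition \ref{smoothing}. The theorem therefore holds for every positive $\br$ with \eqref{A0} for which that estimate is valid. Some restriction is natural. For $\sigma=2$, a wide well in $\br$ lowers the local plasma frequency below its value at infinity, and it is expected to carry time-periodic linear modes. We do not treat that regime.
\end{remark}

\subsection{Difficulties and strategy of the proof}
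Our starting point is the main idea of \cite{CJL}, which in turn builds on \cite{Sh,G,GP}. Quadratic terms are removed by a normal form. Its kernel is singular at zero frequency, and the singularity is paid for by the negative order norm $\|\omega^{-1}U\|_{L^2}$. This norm can be propagated because the nonlinearity carries a factor $\omega$. We observe that \emph{the terms created by the background carry the same factor}; see \eqref{Ueq}. The mechanism can thus survive the loss of translation invariance.

Three obstacles remain. The linearized operator $\cL$ is not a Fourier multiplier, and its coefficients are not small. The normal form rests on conservation of frequency, which now fails. Finally, spatial derivatives do not commute with $\cL$, so that the usual energy method produces quadratic terms of top order. We proceed as follows.

\medskip
\textbf{Step 1} (Normal transformation). We use the normal form of the \emph{uniform} problem and do not adapt it to $\br$. Each resulting error is either cubic or contains a decaying function of $x$. In both cases it belongs to $L^{p'}$ and decays faster than the solution. This leaves room to absorb any fixed loss of derivatives.

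\medskip
\textbf{Step 2} (Resolvent estimate). Under \eqref{A2} the linearized problem, nonlocal part included, has a positive commutator with the generator of dilations. We deduce a resolvent estimate which is uniform up to the thresholds. For this we use Mourre's differential inequality \cite{Mo}, in the form known as the method of the weakly conjugate operator \cite{BKM,Ri}. The passage from the resolvent to local smoothing is that of Kato \cite{Ka}.

\medskip
\textbf{Step 3} (Dispersive estimates for the linear system). We compare $e^{t\cL}$ with $e^{t\cL_0}$ by Duhamel's formula, as in \cite{JSS}. We then iterate an identity for $te^{t\cL}$. It is the time-dependent form of the differentiated resolvent identity familiar from \cite{JK}. The iteration converts local smoothing into the $L^{p'}\to L^p$ decay of the uniform problem, without any expansion of the resolvent.

\medskip
\textbf{Step 4} (Energy estimates). We differentiate in time only and recover spatial derivatives by ellipticity, as is customary in exterior problems \cite{ST}. In place of the density-weighted energy of \cite{CJL} we use the Hessian of the physical energy. The Riesz force then causes no loss of derivatives for any $\sigma$.

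\subsection{Notation and preliminaries}
The constants in $\lesssim$ and $\sim$ may depend on $\sigma,h,\br,p,\beta$ and on Sobolev indices, but never on time or on the solution. We write $\la x\ra=(1+|x|^2)^{1/2}$. The $L^2$ inner product $\la\cdot,\cdot\ra$ is linear in its first argument. The operators $P_\lambda$, $\lambda\in2^{\mathbb Z}$, are the homogeneous Littlewood--Paley projections. We set
\[
\frac1q=\frac12-\frac1p,\qquad R=\frac{\nabla}{|\nabla|},\qquad R^*=-\frac{\nabla}{|\nabla|}\cdot,\qquad
T(U_1,U_2)=\Big(\frac{|\nabla|}{\omega}U_1,\ RU_2\Big).
\]
Thus $R^*R=1$, and $W:=TU$ equals $(n,u)$ for irrotational $u$. By Mikhlin's theorem, $T$, $T^*$ and $\omega\la\nabla\ra^{-1}$ are bounded on $W^{s,r}$ for $1<r<\infty$. We use this without further comment.

The background enters the linear problem through the $4\times4$ matrix
\[
V(x)=\operatorname{diag}\big(h'(\br)-1,\ (\br-1)I_3\big).
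\]
By \eqref{A0} and H\"older's inequality, for every integer $s\ge0$,
\begin{equation}\label{V}
\|Vf\|_{W^{s,p'}}+\|Vf\|_{W^{s,q'}}+\|\la x\ra Vf\|_{H^s}\lesssim\|f\|_{W^{s,p}},\qquad
\|Vf\|_{W^{s,p'}}\lesssim\|\la x\ra^{-1}f\|_{H^s}.
\end{equation}
We also recall Hardy's inequality and its dual form,
\begin{equation}\label{Hardy}
\||x|^{-1}f\|_{L^2}\le2\|\nabla f\|_{L^2},\qquad \|f\|_{\dot H^{-1}}\le2\|xf\|_{L^2}.
\end{equation}

\subsection{Organization of the paper}
Section \ref{sec2} rewrites the system and introduces the normal form. In Section \ref{sec3} we prove the linear and nonlinear decay estimates, assuming a local smoothing estimate and a bilinear estimate. These two are established in Section \ref{sec4}. Section \ref{sec5} contains the energy estimates and the proof of Theorem \ref{main}. Corollary \ref{doping} is proved in Appendix \ref{app}.

\section{Normal transformation}\label{sec2}

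We apply $\omega|\nabla|^{-1}$ to the first equation of \eqref{ER1} and $R^*$ to the second. Since $|\nabla|(1+|\nabla|^{-\sigma})n=\omega U_1$, we obtain the equivalent equation
\begin{equation}\label{Ueq}
\pa_tU=\cL_0\big[U+T^*(VW+\cN)\big],\qquad W=TU,
\end{equation}
where
\[
\cN=\cN(x,W)=\Big(\frac{|u|^2}{2}+h(\br+n)-h(\br)-h'(\br)n,\ nu\Big).
\]
The linear part is
\[
\cL=\cL_0\cH=\cL_0+\cP,\qquad \cH=1+T^*VT,\qquad \cP=\cL_0T^*VT .
\]

\begin{lemma}\label{group}
Let $s\ge0$ be an integer. The operators $\cH$ and $\cA:=R^*\br R$ are isomorphisms of $H^s$, and $K^{-1}\le\cA\le K$ on $L^2$. Moreover,
\begin{equation}\label{elliptic}
\|f\|_{H^{s+1}}\sim\|f\|_{L^2}+\|\cL f\|_{H^s},\qquad \sup_{t\in\R}\|e^{t\cL}f\|_{H^s}\lesssim\|f\|_{H^s}.
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $\cA$ follow from \eqref{A1}. For $TU=(n,u)$ we have
\[
\la\cH U,U\ra=\int_{\R^3}\Big(h'(\br)|n|^2+\big||\nabla|^{-\sigma/2}n\big|^2+\br|u|^2\Big)dx\sim\|U\|_{L^2}^2 .
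\]
Hence both operators are invertible on $L^2$. Their commutators with $\pa^\alpha$ map $H^{|\alpha|-1}$ to $L^2$, which gives invertibility on $H^s$ by induction. The first estimate in \eqref{elliptic} follows from $\|g\|_{H^{s+1}}\sim\|g\|_{L^2}+\|\omega g\|_{H^s}$ with $g=\cH f$. The operator $\cL$, with domain $H^1$, is skew-adjoint for the inner product $\la\cH\cdot,\cdot\ra$. Since $\|f\|_{H^s}\sim\sum_{j\le s}\|\cL^jf\|_{L^2}$, the second estimate follows.
\end{proof}

We split $\cN=\cN_0(W,W)+\cN_1$, where $\cN_0$ is the symmetric bilinear map with
\[
\cN_0(W,W)=\Big(\frac{|u|^2+h''(1)n^2}{2},\ nu\Big).
\]
By Taylor's formula, for small $n$,
\begin{equation}\label{N1}
\cN_1=\big((\br-1)n^2g_1(\br,n)+n^3g_2(\br,n),\ 0\big)
\end{equation}
with smooth functions $g_1,g_2$. The translation invariant part $Q(f,g)=\cL_0T^*\cN_0(Tf,Tg)$ of the nonlinearity has the form
\[
\widehat{Q(f,g)}(\xi)=\omega(\xi)\int_{\R^3}m(\xi,\eta)\big[\hat f(\xi-\eta),\hat g(\eta)\big]\,d\eta .
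\]
The entries of the bilinear map $m$ are linear combinations of products of entries of the symbol of $T$ or $T^*$, evaluated at $\xi$, $\xi-\eta$ and $\eta$.

Let $\Pi_\pm=(1\mp iJ)/2$, so that $\cL_0\Pi_\pm=\pm i\omega\Pi_\pm$. For $\iota\in\{+,-\}^3$ we define
\[
\Phi_\iota(\xi,\eta)=\iota_0\omega(\xi)-\iota_1\omega(\xi-\eta)-\iota_2\omega(\eta)
\]
and
\begin{equation}\label{Bdef}
\widehat{B(f,g)}(\xi)=i\sum_\iota\int_{\R^3}\frac{\omega(\xi)}{\Phi_\iota(\xi,\eta)}\,\Pi_{\iota_0}m(\xi,\eta)\big[\Pi_{\iota_1}\hat f(\xi-\eta),\Pi_{\iota_2}\hat g(\eta)\big]\,d\eta .
\end{equation}
Proposition \ref{bilinear} below shows that $B$ is well defined when $\omega^{-1}f,\omega^{-1}g\in H^\infty$. By construction,
\[
B(\cL_0f,g)+B(f,\cL_0g)=\cL_0B(f,g)+Q(f,g).
\]

Now write \eqref{Ueq} as
\begin{equation}\label{Zeq}
\pa_tU=\cL_0U+\omega F,\qquad F=JT^*(VW+\cN).
\end{equation}
Then
\[
\pa_tB(U,U)=\cL_0B(U,U)+Q(U,U)+B(\omega F,U)+B(U,\omega F).
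\]
We subtract this from $\pa_tU=\cL U+Q(U,U)+\cL_0T^*\cN_1$. The new unknown $U^\flat=U-B(U,U)$ solves
\begin{equation}\label{flat}
\pa_tU^\flat=\cL U^\flat+\cP B(U,U)+\cR,\qquad
\cR=\cL_0T^*\cN_1-B(\omega F,U)-B(U,\omega F).
\end{equation}
Every quadratic term on the right-hand side of \eqref{flat} contains a factor $V$ or $\br-1$.

\section{$L^p$ decay estimates}\label{sec3}

\subsection{Linear flow}
For the uniform background we have
\begin{equation}\label{free}
\|e^{t\cL_0}f\|_{W^{s,p}}\lesssim\la t\ra^{-\beta_0}\|f\|_{W^{s+3,p'}} .
\end{equation}
This is \cite[Proposition 3.1]{CJL} for $0<\sigma<2$, and the classical Klein--Gordon estimate for $\sigma=2$ (see \cite{GPW}). We extend it to admissible backgrounds.

\begin{proposition}\label{decay}
For every $a<\beta_0$ and every $s\ge0$ there is $\ell$ such that
\begin{equation}\label{Da}
\|e^{t\cL}f\|_{W^{s,p}}\lesssim\la t\ra^{-a}\|f\|_{W^{\ell,p'}},\qquad t\ge0 .
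\end{equation}
\end{proposition}

We write $E(t)=e^{t\cL}$, $E_0(t)=e^{t\cL_0}$ and $(E*G)(t)=\int_0^tE(t-t')G(t')\,dt'$. The only spectral information needed is the following estimate, which is proved in Section \ref{sec4}.

\begin{proposition}\label{smoothing}
Uniformly in $\tau\ge1$,
\[
\big\|\la x\ra^{-1}T\big(E*\cL_0T^*G\big)\big\|_{L^2(0,\tau;H^{-1})}\lesssim\|\la x\ra G\|_{L^2(0,\tau;H^1)} .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{decay}]
Each estimate in this proof is asserted for every $s$ and every $\theta>0$, with some finite $\ell=\ell(s,\theta)$. Only finitely many estimates are composed, so the loss of derivatives stays finite. By density we may assume that all functions are smooth. Throughout, $\tau\ge1$. By \eqref{V},
\begin{equation}\label{P}
\|\cP f\|_{W^{s,p'}}\lesssim\min\big\{\|f\|_{W^{s+1,p}},\ \|\la x\ra^{-1}Tf\|_{H^{s+1}}\big\}.
\end{equation}
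Lemma \ref{group} and Sobolev embedding give \eqref{Da} with $a=0$.

\smallskip
$\bullet$ An $L^2_t$ estimate. We claim that
\begin{equation}\label{L2t}
\|E*H\|_{L^2(0,\tau;W^{s,p})}\lesssim\tau^\theta\|H\|_{L^2(0,\tau;W^{\ell,p'})}.
\end{equation}
Two applications of Duhamel's formula give
\[
E*H=E_0*H+E_0*\cP(E_0*H)+E_0*\cP w,\qquad w=E*\cL_0T^*G,\quad G=VT(E_0*H).
\]
Since $\beta_0>1$, the estimates \eqref{free} and \eqref{P} and Young's inequality bound the first two terms. Together with \eqref{V}, they also give
\[
\|\la x\ra G\|_{L^2(0,\tau;H^j)}\lesssim\|H\|_{L^2(0,\tau;W^{j+3,p'})}\quad\text{for every }j .
\]
By Lemma \ref{group}, $\|\la x\ra^{-1}Tw\|_{L^2(0,\tau;H^j)}\lesssim\tau\|G\|_{L^2(0,\tau;H^{j+1})}$. We interpolate this with Proposition \ref{smoothing}, taking $j$ so large that $(s+5)/(j+1)\le\theta$. The result is
\[
\|\la x\ra^{-1}Tw\|_{L^2(0,\tau;H^{s+4})}\lesssim\tau^\theta\|H\|_{L^2(0,\tau;W^{j+4,p'})}.
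\]
The third term is now bounded by \eqref{free} and \eqref{P}. This proves \eqref{L2t}.

\smallskip
$\bullet$ An identity for $tE(t)$. The group property gives $E*Ef=tEf$ and $E_0*E_0f=tE_0f$. Put $g=E_0*Ef$. Duhamel's formula, applied first to $E*Ef$ and then to $Ef$, yields
\begin{equation}\label{identity}
tEf=g+E*\cP g,\qquad g=tE_0f+(tE_0)*\cP Ef .
\end{equation}

\smallskip
$\bullet$ Integrated decay. Suppose that for some $c>0$ and all $s$,
\begin{equation}\label{L1t}
\|Ef\|_{L^1(0,\tau;W^{s,p})}\lesssim\tau^{c}\|f\|_{W^{\ell,p'}} .
\end{equation}
This is true for $c=1$. As $\beta_0<3/2$, we have $\|t\la t\ra^{-\beta_0}\|_{L^2(0,\tau)}\lesssim\tau^{3/2-\beta_0}$. Young's inequality and \eqref{P} then give
\[
\|g\|_{L^2(0,\tau;W^{s,p})}\lesssim\tau^{\frac32-\beta_0+c}\|f\|_{W^{\ell,p'}} .
\]
By \eqref{identity} and \eqref{L2t},
\begin{equation}\label{tE}
\|tEf\|_{L^2(0,\tau;W^{s,p})}\lesssim\tau^{\frac32-\beta_0+c+\theta}\|f\|_{W^{\ell,p'}} .
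\end{equation}
Hence the $L^1(\tau/2,\tau;W^{s,p})$ norm of $Ef$ is at most $C\tau^{1-\beta_0+c+\theta}\|f\|_{W^{\ell,p'}}$. Summing over dyadic $\tau$, we obtain \eqref{L1t} with $c$ replaced by any number larger than $\max\{0,c-(\beta_0-1)\}$. After finitely many steps, \eqref{L1t} and \eqref{tE} hold for any prescribed $c>0$.

We apply \eqref{tE} with $\tau=t+1$ to $f$ and to $\cL f$. Since $\pa_tEf=E\cL f$, the embedding $H^1(t,t+1)\subset L^\infty(t,t+1)$ proves \eqref{Da} for every $a<\beta_0-1/2$.

\smallskip
$\bullet$ Pointwise decay. Suppose that \eqref{Da} holds, for all $s$, with some $0\le a<1$. Then \eqref{identity}, \eqref{free} and \eqref{P} give
\[
\|g(t)\|_{W^{s,p}}\lesssim\la t\ra^{2-\beta_0-a}\|f\|_{W^{\ell,p'}},\qquad
\|(E*\cP g)(t)\|_{W^{s,p}}\lesssim\la t\ra^{3-\beta_0-2a}\|f\|_{W^{\ell,p'}} .
\]
Thus \eqref{Da} holds with $a$ replaced by $2a+\beta_0-2$. This map doubles the distance from $a$ to $2-\beta_0$. Because $\beta_0>5/4$, we may start from some $a\in(2-\beta_0,\beta_0-1/2)$. After finitely many steps we have \eqref{Da} for every $a<1$. One more step gives it for every $a<\beta_0$.
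\end{proof}

\subsection{Decay estimates}
We call $(r_1,r_2)$ an \emph{$r$-pair} if
\[
r\le r_1,r_2<\infty\qquad\text{and}\qquad\frac1r<\frac1{r_1}+\frac1{r_2}\le1 .
\]
The next estimate is also proved in Section \ref{sec4}. As in \cite{CJL}, the singularity of $1/\Phi_\iota$ is placed on an input in the form of $\omega^{-1}$.

\begin{proposition}\label{bilinear}
Let $1<r<\infty$, and let $(r_1,r_2)$ be an $r$-pair. For every integer $s\ge0$,
\[
\|B(f,g)\|_{W^{s,r}}\lesssim\|\omega^{-1}f\|_{W^{s+21,r_1}}\|g\|_{W^{s+21,r_2}}+\|f\|_{W^{s+21,r_1}}\|\omega^{-1}g\|_{W^{s+21,r_2}} .
\]
\end{proposition}

We can now fix the regularity. Let $\ell\ge2$ be given by Proposition \ref{decay} for $s=2$ and $a=\beta$. Set $k=\ell+30$ and choose an integer $N\ge kp^2+2$. Until the end of Section \ref{sec5.1}, $U$ is a smooth solution on $[0,t_*]$, $t_*\ge1$, such that
\begin{equation}\label{boot}
\|U_0\|_Y=\e\le\e_1,\qquad\sup_{0\le t\le t_*}\|U(t)\|_X\le\e_1,
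\end{equation}
where $\e_1$ is sufficiently small.

\begin{theorem}\label{nldecay}
Under \eqref{boot}, for $0\le t\le t_*$,
\[
\|U(t)\|_{W^{2,p}}\lesssim(\e+\e_1^2)\la t\ra^{-\beta},\qquad \|\cR(t)\|_{W^{\ell,p'}}\lesssim\e_1^2\la t\ra^{-\beta}.
\]
\end{theorem}

\begin{proof}
Put $Z=\omega^{-1}U$, so that $\|Z\|_{H^N}\lesssim\e_1$. We first show that $Z$ decays slightly in $L^q$. H\"older's inequality gives $\|U\|_{L^q}\lesssim\e_1\la t\ra^{-\vartheta}$ with $\vartheta=2/(p-2)$. By Bernstein's inequality and $\omega(\xi)\ge|\xi|$, for every $\mu>0$,
\[
\|Z\|_{L^q}\lesssim\mu^{3/p}\|Z\|_{L^2}+\mu^{-1}\|U\|_{L^q}.
\]
The choice $\mu=\la t\ra^{-\vartheta/2}$ yields $\|Z\|_{L^q}\lesssim\e_1\la t\ra^{-3/p^2}$. We interpolate this with $\|Z\|_{W^{2k,q}}\lesssim\e_1$, and the decay of $U$ in $L^p$ with $\|U\|_{W^{N-2,p}}\lesssim\e_1$:
\begin{equation}\label{Zq}
\|Z\|_{W^{k,q}}\lesssim\e_1\la t\ra^{-\frac3{2p^2}},\qquad
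\|U\|_{W^{k,p}}\lesssim\e_1\la t\ra^{-\beta(1-\frac k{N-2})}.
\end{equation}
By the choice of $N$ and $\beta<3/2$,
\begin{equation}\label{key}
D(t):=\|Z\|_{W^{k,q}}\|U\|_{W^{k,p}}\lesssim\e_1^2\la t\ra^{-\beta}.
\end{equation}
We shall bound every nonlinear term by $D(t)$, using that $\|U\|_{W^{k-1,q}}+\|Z\|_{W^{k-2,p}}\lesssim\|Z\|_{W^{k,q}}$.

\smallskip
$\bullet$ Estimates for $B(U,U)$. Since $(p,p)$ is a $p$-pair and $(2,2)$ is a $p'$-pair, Proposition \ref{bilinear} and \eqref{P} give
\[
\|B(U,U)\|_{W^{\ell+1,p}}+\|\cP B(U,U)\|_{W^{\ell,p'}}\lesssim D(t),\qquad\|B(U_0,U_0)\|_{W^{\ell,p'}}\lesssim\e^2 .
\]

\smallskip
$\bullet$ Estimates for $\cN_1$. We have $1/p+2/q=1/p'$ and $\br-1\in W^{k,q}$. Hence \eqref{N1} and the Leibniz rule imply
\[
\|\cL_0T^*\cN_1\|_{W^{\ell,p'}}\lesssim\|U\|_{W^{\ell+1,p}}\|U\|_{W^{\ell+1,q}}\lesssim D(t).
\]

\smallskip
$\bullet$ Estimates for the terms with $F$. By \eqref{V} and $1/q'=1/p+1/2$,
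\[
\|F\|_{W^{k,q'}}\lesssim\|U\|_{W^{k,p}}\big(1+\|U\|_{H^k}\big)\lesssim\|U\|_{W^{k,p}} .
\]
Both $(q',q)$ and $(q,q')$ are $p'$-pairs. Therefore
\[
\|B(\omega F,U)\|_{W^{\ell,p'}}+\|B(U,\omega F)\|_{W^{\ell,p'}}\lesssim\|F\|_{W^{k,q'}}\|Z\|_{W^{k,q}}\lesssim D(t).
\]

This proves the bound for $\cR$. Finally, \eqref{flat} and Proposition \ref{decay} give
\[
\|U^\flat(t)\|_{W^{2,p}}\lesssim\e\la t\ra^{-\beta}+\e_1^2\int_0^t\la t-t'\ra^{-\beta}\la t'\ra^{-\beta}\,dt'\lesssim(\e+\e_1^2)\la t\ra^{-\beta}.
\]
Adding the estimate for $B(U,U)$ finishes the proof.
\end{proof}

\section{Estimates of the resolvent and of the kernel}\label{sec4}

\subsection{Estimates of the resolvent}
The second order form of the linearized system involves the operators
\[
\Theta(z)=\cK-z\cA^{-1},\qquad\cK=|\nabla|^{2-\sigma}+|\nabla|\,h'(\br)\,|\nabla| .
\]
They map $H^1$ to $H^{-1}$. We only need spectral parameters with
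\begin{equation}\label{zrange}
\im z\ne0,\qquad|z|\le2+\re z .
\end{equation}
For such $z$ we put
\[
\|f\|_z^2=
\begin{cases}
\|\nabla f\|_{L^2}^2+(2-\sigma)\||\nabla|^{1-\frac\sigma2}f\|_{L^2}^2&\text{if }\re z\le4K,\\[1mm]
\|\nabla f\|_{L^2}^2+|z|\,\|f\|_{L^2}^2&\text{if }\re z>4K,
\end{cases}
\]
and we let $\|\cdot\|_{z,*}$ be the dual norm. With $\Gamma=x\cdot\nabla+3/2$, define
\[
[f]_z=\|f\|_{z,*}+\|\Gamma f\|_{z,*}.
\]

\begin{lemma}\label{resolvent}
For $z$ as in \eqref{zrange}, $\Theta(z)$ is invertible, and uniformly in $z$,
\[
|\la\Theta(z)^{-1}f,g\ra|\lesssim[f]_z[g]_z .
\]
\end{lemma}

\begin{proof}
By conjugation and polarization we may assume $\im z>0$ and $g=f$. If $\re z\le0$, then $\re\la\Theta(z)v,v\ra\ge\la\cK v,v\ra\gtrsim\|v\|_z^2$ and $|\im\la\Theta(z)v,v\ra|\gtrsim\im z\,\|v\|_{L^2}^2$. The claim then follows from the Lax--Milgram lemma. We assume from now on that $\re z>0$.

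\smallskip
$\bullet$ The commutator. Let $D_\theta f(x)=e^{3\theta/2}f(e^\theta x)$, so that $\Gamma$ generates $D_\theta$. Take $\kappa=0$ if $\re z\le4K$, and $\kappa=1/(4K^2)$ otherwise. With $\br_\theta(x)=\br(e^{-\theta}x)$ and $\cA_\theta=R^*\br_\theta R$, we have
\[
\Theta_\theta:=e^{-\kappa\theta}D_\theta^*\Theta(z)D_\theta
=e^{-\kappa\theta}\Big(e^{(2-\sigma)\theta}|\nabla|^{2-\sigma}+e^{2\theta}|\nabla|h'(\br_\theta)|\nabla|-z\cA_\theta^{-1}\Big).
\]
By \eqref{A0}, this is a smooth function of $\theta$ in the operator norm from $H^1$ to $H^{-1}$. Let $M$ and $M_2$ be its first and second derivatives at $\theta=0$. We claim that
\begin{equation}\label{comm}
\re\la Mv,v\ra\gtrsim\|v\|_z^2,\qquad|\la M_2v,v'\ra|\lesssim\|v\|_z\|v'\|_z .
\end{equation}
Differentiation gives
\begin{equation}\label{M}
\begin{aligned}
\re\la Mv,v\ra&=(2-\sigma-\kappa)\||\nabla|^{1-\frac\sigma2}v\|_{L^2}^2
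+\int_{\R^3}\Big((2-\kappa)h'(\br)-x\cdot\nabla\big(h'(\br)\big)\Big)\big||\nabla|v\big|^2dx\\
&\quad+\re z\int_{\R^3}(\kappa\br-x\cdot\nabla\br)\,|R\cA^{-1}v|^2\,dx .
\end{aligned}
\end{equation}

Suppose first that $\re z\le4K$. The identity $\cA^{-1}=1-\cA^{-1}R^*(\br-1)R$, together with \eqref{A1} and \eqref{Hardy}, gives
\begin{equation}\label{loc}
\|\la x\ra^{-1}R\cA^{-1}v\|_{L^2}\le2\|\nabla v\|_{L^2}+K\|(\br-1)Rv\|_{L^2}\le4K^2\|\nabla v\|_{L^2}.
\end{equation}
By \eqref{A2}, the second term of \eqref{M} is at least $K^{-1}\|\nabla v\|_{L^2}^2$. The third is at least
\[
-4K\cdot2^{-7}K^{-6}\cdot16K^4\|\nabla v\|_{L^2}^2=-\frac1{2K}\|\nabla v\|_{L^2}^2 .
\]
This proves the first half of \eqref{comm}. For the second half, note that $|z|\lesssim1$ and, at $\theta=0$,
\[
\pa_\theta^2\cA_\theta^{-1}=2\cA^{-1}\cA'\cA^{-1}\cA'\cA^{-1}-\cA^{-1}\cA''\cA^{-1},
\]
where $\cA'=-R^*(x\cdot\nabla\br)R$ and $\cA''=R^*((x\cdot\nabla)^2\br)R$. The coefficients here are $O(\la x\ra^{-3})$, so \eqref{loc} bounds this contribution by $\|\nabla v\|_{L^2}\|\nabla v'\|_{L^2}$. The contribution of $\cK$ is clearly bounded by $\|v\|_z\|v'\|_z$.

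Now suppose that $\re z>4K$. We use $|\xi|^{2-\sigma}\le1+|\xi|^2$, $\kappa\le1/(4K)$ and $\kappa h'(\br)\le1/(4K)$. The first two terms of \eqref{M} then add up to at least
\[
\frac1{2K}\|\nabla v\|_{L^2}^2-\kappa\|v\|_{L^2}^2 .
\]
Moreover, $x\cdot\nabla\br\le\kappa\br/2$ by \eqref{A2}. So the third term is at least
\[
\frac\kappa2\re z\,\la\cA^{-1}v,v\ra\ge\frac{\kappa\re z}{2K}\|v\|_{L^2}^2 .
\]
Since $\re z>4K$ and $|z|\le2\re z$, the first half of \eqref{comm} follows. The second half is immediate in this case, because $\cA_\theta^{-1}$ and its derivatives are bounded on $L^2$.

\smallskip
$\bullet$ The differential inequality. For $0\le\delta\le1$ we have
\[
-\im\la(\Theta(z)-i\delta M)v,v\ra=\im z\,\la\cA^{-1}v,v\ra+\delta\re\la Mv,v\ra .
\]
The real part of the same form is at least $K^{-1}\|\nabla v\|_{L^2}^2-C|z|\|v\|_{L^2}^2$. By the Lax--Milgram lemma, $S_\delta=(\Theta(z)-i\delta M)^{-1}$ exists and is smooth in $\delta\in[0,1]$. Let $\varphi(\delta)=\la S_\delta f,f\ra$. Taking $v=S_\delta f$ and $v=S_\delta^*f$ above and using \eqref{comm}, we get
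\begin{equation}\label{quad}
\delta\|S_\delta f\|_z^2+\delta\|S_\delta^*f\|_z^2\lesssim|\varphi(\delta)| .
\end{equation}
In particular, $|\varphi(1)|\lesssim|\varphi(1)|^{1/2}\|f\|_{z,*}$, so that $|\varphi(1)|\lesssim\|f\|_{z,*}^2$.

The group property of $D_\theta$ gives $\pa_\theta\Theta_\theta=e^{-\kappa\theta}D_\theta^*MD_\theta$. Consequently,
\[
\big\la(\Theta_\theta-i\delta\pa_\theta\Theta_\theta)^{-1}f,f\big\ra=e^{\kappa\theta}\la S_\delta D_\theta f,D_\theta f\ra .
\]
Since $f,\Gamma f\in H^{-1}$, we may differentiate at $\theta=0$:
\[
-\la(M-i\delta M_2)S_\delta f,S_\delta^*f\ra=\kappa\varphi+\la\Gamma f,S_\delta^*f\ra+\la S_\delta f,\Gamma f\ra .
\]
On the other hand, $\varphi'(\delta)=i\la MS_\delta f,S_\delta^*f\ra$. Thus \eqref{comm} and \eqref{quad} imply
\[
|\varphi'|\lesssim|\varphi|+\delta^{-1/2}|\varphi|^{1/2}\|\Gamma f\|_{z,*}\lesssim\delta^{-1/2}\big(|\varphi|+\|\Gamma f\|_{z,*}^2\big).
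\]
Gr\"onwall's lemma, applied from $\delta=1$ to $\delta=0$, gives $|\varphi(0)|\lesssim[f]_z^2$.
\end{proof}

\subsection{Proof of Proposition \ref{smoothing}}
We may assume that $G=(G_0,G')$ is smooth, and we extend it by zero for $t>\tau$. Here $G_0$ is the scalar component and $G'$ the vector component. Let $w=(w_1,w_2)=E*\cL_0T^*G$. The first component of the equation for $w$ reads $\pa_tw_1=\omega(\cA w_2+R^*G')$. Hence $w_1=\omega v$, where
\[
\pa_tv=\cA w_2+R^*G',\qquad\pa_tw_2=-\cK v-|\nabla|G_0,\qquad v(0)=w_2(0)=0 .
\]
Moreover $Tw=(|\nabla|v,Rw_2)$.

The functions $v$ and $w_2$ grow at most linearly in every $H^s$. We take their Laplace transforms in time, denoted by a tilde, at $\nu=\tau^{-1}+iy$ with $y\neq0$. The number $z=-\nu^2$ satisfies \eqref{zrange}, because $|z|=\re z+2\tau^{-2}$. We find
\[
\tilde w_2=\cA^{-1}(\nu\tilde v-R^*\tilde G'),\qquad
\Theta(z)\tilde v=\nu\cA^{-1}R^*\tilde G'-|\nabla|\tilde G_0 .
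\]
For a test function $\Psi=(\Psi_0,\Psi')$, it follows that
\begin{equation}\label{pair}
\la T\tilde w,\Psi\ra=\big\la\Theta(z)^{-1}\big(\nu\cA^{-1}R^*\tilde G'-|\nabla|\tilde G_0\big),\ |\nabla|\Psi_0+\bar\nu\cA^{-1}R^*\Psi'\big\ra-\la\cA^{-1}R^*\tilde G',R^*\Psi'\ra .
\end{equation}

We claim that
\begin{equation}\label{data}
\big[|\nabla|\Psi_0\big]_z+|\nu|\,\big[\cA^{-1}R^*\Psi'\big]_z\lesssim\|\la x\ra\Psi\|_{H^1}.
\end{equation}
The first term is bounded because $\|\cdot\|_{z,*}\le\|\cdot\|_{\dot H^{-1}}$ and $\Gamma|\nabla|=|\nabla|(\Gamma-1)$. For the second term we write
\[
\cA^{-1}R^*\Psi'=R^*\Psi'',\qquad\Psi''=\Psi'-(\br-1)R\cA^{-1}R^*\Psi' .
\]
By Lemma \ref{group}, $\|\la x\ra\Psi''\|_{H^1}\lesssim\|\la x\ra\Psi'\|_{H^1}$. Note also that $\Gamma$ commutes with $R^*$.

If $\re z>4K$, then $|\nu|\,\|\cdot\|_{z,*}\le\|\cdot\|_{L^2}$, and \eqref{data} follows. If $\re z\le4K$, then $|\nu|\lesssim1$. In this case we use \eqref{Hardy} and $\Gamma\Psi''=\sum_j\pa_j(x_j\Psi'')-\frac32\Psi''$ to get
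\[
\|\Psi''\|_{\dot H^{-1}}+\|\Gamma\Psi''\|_{\dot H^{-1}}\lesssim\|x\Psi''\|_{L^2}.
\]
This proves \eqref{data}.

We apply \eqref{data} to $\Psi$ and to $\tilde G$. Then Lemma \ref{resolvent} and \eqref{pair} give
\[
\|\la x\ra^{-1}T\tilde w(\nu)\|_{H^{-1}}\lesssim\|\la x\ra\tilde G(\nu)\|_{H^1},
\]
uniformly in $y$ and $\tau$. Plancherel's theorem in $y$ yields the asserted estimate with the weight $e^{-t/\tau}$ on both sides. This weight is comparable to $1$ on $(0,\tau)$. \qed

\subsection{Estimates of the phase function}
The following bound is a variant of \cite[Lemma 4.1]{CJL}.

\begin{lemma}\label{phase}
Let $r=\min\{|\xi|,|\xi-\eta|,|\eta|\}>0$. Then $|\Phi_\iota(\xi,\eta)|\gtrsim\omega(r)\la r\ra^{-2}$ for every $\iota$.
\end{lemma}

\begin{proof}
Let $r\le r'\le r''$ be the three lengths, so that $r''\le r+r'$. The function $\omega$ is increasing, while $g(r)=\omega(r)/r=(1+r^{-\sigma})^{1/2}$ is decreasing. Hence
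\[
\omega(r)+\omega(r')-\omega(r'')\ge rg(r)+r'g(r')-(r+r')g(r+r')\ge r\big(g(r)-g(2r)\big).
\]
Since $g(2r)^2/g(r)^2=1-(1-2^{-\sigma})/(1+r^\sigma)$, the right-hand side is at least
\[
\frac{1-2^{-\sigma}}{2(1+r^\sigma)}\,\omega(r).
\]
For any choice of signs, $|\Phi_\iota|\ge\omega(r)+\omega(r')-\omega(r'')$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{bilinear}}
We decompose $B(f,g)$ into the pieces $P_{\lambda_0}B(P_{\lambda_1}f,P_{\lambda_2}g)$. Let $\mu$ and $\Lambda$ be the smallest and the largest of $\lambda_0,\lambda_1,\lambda_2$. A piece vanishes unless the two largest of these numbers are comparable.

Among $\xi$, $\xi-\eta$, $\eta$, let $\zeta$ be the frequency of size $\mu$, and let $\zeta'$ be one of the other two. The third frequency is $\pm\zeta'\pm\zeta$. By a \emph{scaled derivative} we mean $(\mu\pa_\zeta)^\alpha(\Lambda\pa_{\zeta'})^{\alpha'}$. The frequency cutoffs and the symbol $m$ have bounded scaled derivatives, and $|\pa^\alpha\omega(\xi)|\lesssim\omega(\xi)|\xi|^{-|\alpha|}$.

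We claim that all scaled derivatives of $\Phi_\iota$ are $O(\la\Lambda\ra^2|\Phi_\iota|)$. There are three cases.
\begin{itemize}
\item If $\mu\sim\Lambda$, they are $O(\omega(\mu))$, and Lemma \ref{phase} applies.
\item If $\mu\ll\Lambda$ and the two large frequencies enter $\Phi_\iota$ with opposite signs, the mean value theorem bounds them by $C(\omega(\mu)+\mu\,\omega(\Lambda)/\Lambda)\lesssim\omega(\mu)$. Lemma \ref{phase} applies again.
\item If $\mu\ll\Lambda$ and the two large frequencies enter with the same sign, they are $O(\omega(\Lambda))$, while $|\Phi_\iota|\gtrsim\omega(\Lambda)$.
\end{itemize}

It follows that the scaled derivatives of order at most $7$ of the localized symbol in \eqref{Bdef} are $O(\la\Lambda\ra^{16}\omega(\lambda_0)/\omega(\mu))$. The same bound then holds for the $L^1(\R^6)$ norm of its inverse Fourier transform. By the inequalities of Minkowski and H\"older,
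\[
\|P_{\lambda_0}B(P_{\lambda_1}f,P_{\lambda_2}g)\|_{L^{a}}\lesssim\la\Lambda\ra^{16}\frac{\omega(\lambda_0)}{\omega(\mu)}\|P_{\lambda_1}f\|_{L^{a_1}}\|P_{\lambda_2}g\|_{L^{a_2}}
\]
whenever $1/a=1/a_1+1/a_2\le1$.

We now apply Bernstein's inequality to whichever of the output and the two inputs has frequency $\mu$. The definition of an $r$-pair keeps all exponents in $[1,\infty]$. With $\chi=3(1/r_1+1/r_2-1/r)\in(0,3)$, we obtain
\[
\|P_{\lambda_0}B(P_{\lambda_1}f,P_{\lambda_2}g)\|_{W^{s,r}}\lesssim\mu^\chi\la\Lambda\ra^{s+16}\frac{\omega(\lambda_0)}{\omega(\mu)}\|P_{\lambda_1}f\|_{L^{r_1}}\|P_{\lambda_2}g\|_{L^{r_2}} .
\]
In all cases,
\[
\frac{\omega(\lambda_0)}{\omega(\mu)}\lesssim\la\Lambda\ra\Big(\frac1{\omega(\lambda_1)}+\frac1{\omega(\lambda_2)}\Big),\qquad\max\{\lambda_1,\lambda_2\}\sim\Lambda .
\]
Each piece is therefore bounded by $\mu^\chi\la\Lambda\ra^{-4}$ times the right-hand side of the asserted estimate. Since $\sum_{\mu\le\Lambda}\mu^\chi\lesssim\Lambda^\chi$ and $0<\chi<3$, the sum over all pieces converges. \qed

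\section{Global-in-time well-posedness}\label{sec5}

\subsection{Energy estimates}\label{sec5.1}
We begin with the norm of negative order.

\begin{lemma}\label{negative}
Under \eqref{boot}, $\|\omega^{-1}U(t)\|_{L^2}\lesssim\e+\e_1^2$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
By \eqref{Zeq}, $Z=\omega^{-1}U$ solves $\pa_tZ=\cL_0Z+F$. Moreover, \eqref{V} gives
\[
\|F\|_{L^2}\lesssim\|U\|_{L^p}\big(1+\|U\|_{L^q}\big)\lesssim\|U\|_{L^p}.
\]
The group $e^{t\cL_0}$ is unitary. The claim thus follows from Theorem \ref{nldecay} and $\beta>1$.
\end{proof}

The derivative of $\cN$ with respect to $W$ is the \emph{symmetric} matrix
\[
\cN'(x,W)=\begin{pmatrix}h'(\br+n)-h'(\br)&u^{T}\\ u&nI_3\end{pmatrix}=O(|W|).
\]
All higher order estimates rest on the following observation.

\begin{lemma}\label{sym}
Let $A(t,x)$ be a real symmetric matrix with $\|A\|_{L^\infty}$ sufficiently small, and put $\cH_A=\cH+T^*AT$. Then $\la\cH_Af,f\ra\sim\|f\|_{L^2}^2$. Every smooth real solution of $\pa_tf=\cL_0(\cH_Af+T^*G)$ satisfies
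\[
\Big|\frac d{dt}\la\cH_Af,f\ra\Big|\lesssim\|\pa_tA\|_{L^\infty}\|f\|_{L^2}^2+\|G\|_{H^1}\|f\|_{L^2}.
\]
The same holds, uniformly in $\lambda$, if $\cL_0$ is replaced by $\mathbf 1_{|\nabla|\le\lambda}\cL_0$.
\end{lemma}

\begin{proof}
The equivalence of norms follows from the proof of Lemma \ref{group}. Since $\cL_0$ is skew-adjoint, $\la\cL_0\cH_Af,\cH_Af\ra=0$. The derivative therefore equals $\la(\pa_tA)Tf,Tf\ra+2\la\cL_0T^*G,\cH_Af\ra$. The truncated operator is skew-adjoint as well.
\end{proof}

\begin{lemma}\label{energy}
Under \eqref{boot}, $\|U(t)\|_{H^N}\lesssim\e+\e_1^{3/2}$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
We first compare derivatives in time and in space. Put
\[
\mathcal E_j(t)=\sum_{i=0}^j\|\pa_t^iU(t)\|_{H^{N-i}} .
\]
For $j\le N-1$,
\begin{equation}\label{dt}
\pa_t^{j+1}U=\cL\pa_t^jU+\cL_0T^*\pa_t^j\cN .
\end{equation}
If $\mathcal E_j$ is small, then $\|\pa_t^j\cN\|_{H^{N-j}}\lesssim\mathcal E_j^2$. Indeed, each term given by the chain rule has at least two factors which are $W$ or derivatives of $W$, and at most one of them carries more than $N/2$ derivatives. By upward induction in \eqref{dt},
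\[
\mathcal E_N\lesssim\|U\|_{H^N}\le\e_1 .
\]
Conversely, \eqref{elliptic} and \eqref{dt} give
\[
\|\pa_t^jU\|_{H^{N-j}}\lesssim\|\pa_t^jU\|_{L^2}+\|\pa_t^{j+1}U\|_{H^{N-j-1}}+\mathcal E_N^2 .
\]
By downward induction and the smallness of $\mathcal E_N$,
\begin{equation}\label{equiv}
\|U\|_{H^N}\sim\mathcal E_N\sim\sum_{j=0}^N\|\pa_t^jU\|_{L^2}.
\end{equation}
We also note that, by \eqref{Ueq} and $W^{1,p}\subset L^\infty$,
\begin{equation}\label{Linf}
\|W\|_{L^\infty}+\|\nabla_{t,x}W\|_{L^\infty}\lesssim\|U\|_{W^{2,p}}\le\e_1\la t\ra^{-\beta}.
\end{equation}

We now apply Lemma \ref{sym} to $f=\pa_t^jU$. For $j=0$ we take $A=\int_0^1\cN'(x,\theta W)\,d\theta$ and $G=G_0:=0$. For $1\le j\le N$ we take
\[
A=\cN'(x,W),\qquad G=G_j:=\pa_t^j\cN-\cN'(x,W)\pa_t^jW .
\]
The background produces no commutator, because it does not depend on time. In both cases $\|\pa_tA\|_{L^\infty}\lesssim\e_1\la t\ra^{-\beta}$.

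The functions $G_j$ and $\nabla G_j$ are sums of products, with bounded coefficients, of at least two factors $\pa_{t,x}^{\alpha_i}W$. Here $|\alpha_i|\ge1$ and $\sum_i|\alpha_i|\le N+1$. Let $I\subset[0,t_*]$ be an interval of length one, and let $\Omega=I\times\R^3$. We apply Moser's product inequality on $\Omega$ to the function $\nabla_{t,x}W$. Together with \eqref{equiv} and \eqref{Linf}, it gives
\[
\|G_j\|_{L^2(I;H^1)}\lesssim\|\nabla_{t,x}W\|_{L^\infty(\Omega)}\|\nabla_{t,x}W\|_{H^{N-1}(\Omega)}\lesssim\e_1^2\la\inf I\ra^{-\beta}.
\]
We cover $[0,t_*]$ by such intervals with bounded overlap. As $\beta>1$, we get $\|G_j\|_{L^1(0,t_*;H^1)}\lesssim\e_1^2$. Lemma \ref{sym} now yields
\[
\|\pa_t^jU(t)\|_{L^2}^2\lesssim\|\pa_t^jU(0)\|_{L^2}^2+\e_1^3\lesssim\e^2+\e_1^3,\qquad0\le j\le N .
\]
The conclusion follows from \eqref{equiv}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
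Local existence follows from the usual energy method (see \cite{Ma}, and \cite{CJ} for Riesz forces), with Lemma \ref{sym} providing the symmetrizer. We recall the argument. Truncate the data and the operator $\cL_0$ in \eqref{Ueq} to frequencies at most $\lambda$. Apply Lemma \ref{sym} to $f=U$ as before, and to $f=\pa_x^\alpha U$, $1\le|\alpha|\le s$, with
\[
A=\cN'(x,W),\qquad G=\pa_x^\alpha(VW+\cN)-(V+\cN')\pa_x^\alpha W .
\]
While $\|U\|_{H^3}$ is small, Moser's inequality gives $\|G\|_{H^1}\le C_s\|U\|_{H^s}$. Hence $\|U(t)\|_{H^s}\le C_se^{C_st}\|U_0\|_{H^s}$ for every $s$, uniformly in $\lambda$. We may therefore pass to the limit by compactness. Uniqueness follows from Lemma \ref{sym}, applied to the difference of two solutions with $A$ equal to the average of $\cN'$ along the segment joining them.

For small $\e$ we thus obtain a solution $U\in C^\infty([0,t^*);H^\infty)$ with $t^*>1$. It can be continued as long as $\|U\|_{H^N}$ stays small. By \eqref{Zeq}, $\omega^{-1}U$ is a smooth function of time with values in $H^\infty$. Consequently $\|U(t)\|_X$ is continuous in $t$, and it is $O(\e)$ on $[0,1]$.

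Theorem \ref{nldecay} and Lemmas \ref{negative} and \ref{energy} show that \eqref{boot} implies
\[
\sup_{0\le t\le t_*}\|U(t)\|_X\le C_0\big(\e+\e_1^{3/2}\big),
\]
with $C_0$ independent of $t_*$. We enlarge $C_0$ so that $C_0\ge1$ and $\|U(t)\|_X\le C_0\e$ on $[0,1]$, and we take $\e_1=4C_0\e$. For small $\e$ the right-hand side above is at most $\e_1/2$. By continuity, the solution is global and $\|U(t)\|_X\le4C_0\e$ for all $t\ge0$. The bound in $W^{1,\infty}$ follows from \eqref{Linf}.

It remains to prove scattering. We rewrite \eqref{flat} as
\[
\pa_tU^\flat=\cL_0U^\flat+\cP U+\cR .
\]
By \eqref{V}, Theorem \ref{nldecay} and $W^{2,p'}\subset L^2$, we have $\|\cP U+\cR\|_{L^2}\lesssim\e\la t\ra^{-\beta}$. Hence $e^{-t\cL_0}U^\flat(t)$ converges in $L^2$ to some $U_+$. Since $(q,q)$ is a $2$-pair, Proposition \ref{bilinear} and \eqref{Zq} give
\[
\|B(U,U)\|_{L^2}\lesssim\|Z\|_{W^{k,q}}^2\to0 .
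\]
Thus $e^{-t\cL_0}U(t)\to U_+$ in $L^2$. This family is bounded in $H^N$, so $U_+\in H^N$ and the convergence holds in $H^{N-1}$. \qed

\appendix

\section{Proof of Corollary \ref{doping}}\label{app}

We may assume that $b$ takes its values in $I=[\frac12\inf b_*,\,2\sup b_*]$. Let $g$ be the inverse of $\rho\mapsto h(\rho)-h(1)$ on $I$. We extend it smoothly to $\R$, in such a way that $g'$ lies between two positive constants. With $\br=g(y)$, equation \eqref{steady} becomes
\begin{equation}\label{yeq}
-\Delta y+g(y)=b .
\end{equation}
This is the Euler--Lagrange equation of a strictly convex and coercive functional on $H^1$, so it has a unique solution in $H^1$. By elliptic regularity, $y\in H^\infty$. The maximum principle gives $\inf b\le g(y)\le\sup b$. Hence $\br=g(y)$ does solve \eqref{steady}.

We need one linear estimate. Let $w$ tend to zero at infinity and solve $-\Delta w+c(x)w=f$, where $0<c_0\le c(x)\le c_1$. Given $j\ge0$, we have $|\Delta\la x/L\ra^{-j}|\le\frac{c_0}2\la x/L\ra^{-j}$ for large $L$. Comparison with this function and the interior gradient estimate give
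\begin{equation}\label{barrier}
\|\la x\ra^jw\|_{L^\infty}+\|\la x\ra^j\nabla w\|_{L^\infty}\lesssim\|\la x\ra^jf\|_{L^\infty}.
\end{equation}
We apply this with $w=y$, $c=\int_0^1g'(\theta y)\,d\theta$ and $f=b-1$. It shows that $y$ decays rapidly. By interpolation with $y\in H^\infty$, so do all its derivatives. Thus $\br-1$ is a Schwartz function, and \eqref{A0} holds.

Let $y_*$ and $\br_*$ correspond to $b_*$. In case (i), $\br_*\equiv1$. In case (ii), $y_*$ is radial by uniqueness. The function $\pa_1y_*$ then vanishes on $\{x_1=0\}$ and satisfies
\[
-\Delta\pa_1y_*+g'(y_*)\pa_1y_*=\pa_1b_*\le0\quad\text{in }\{x_1>0\}.
\]
By the maximum principle, $\pa_1y_*\le0$ there. In both cases we conclude that
\[
x\cdot\nabla\br_*\le0,\qquad 2h'(\br_*)-x\cdot\nabla\big(h'(\br_*)\big)\ge2h'(\br_*).
\]
Hence $\br_*$ satisfies \eqref{A1} and \eqref{A2} for some $K_*$.

Finally, \eqref{yeq} and \eqref{barrier}, applied to $w=y-y_*$ with $j=3$, give
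\[
\|\la x\ra^3(\br-\br_*)\|_{L^\infty}+\|\la x\ra^3\nabla(\br-\br_*)\|_{L^\infty}\lesssim\|\la x\ra^3(b-b_*)\|_{L^\infty}.
\]
If the right-hand side is small enough, then $\br$ satisfies \eqref{A1} and \eqref{A2} with $K=2K_*$. \qed

\end{document}
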